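\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ke}{\kappa_\varepsilon}
\newcommand{\cA}{\mathcal A_\varepsilon}
\newcommand{\cB}{\mathcal B_\varepsilon}
\newcommand{\cS}{\mathcal S_\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}

\title[From the quantum Boltzmann equation to the Landau equation]{The semiclassical limit from the spatially inhomogeneous quantum Boltzmann equation to the Landau equation}
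\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We derive the Landau equation with Coulomb kernel from the spatially inhomogeneous quantum Boltzmann equation in the weak-coupling regime, as the Planck constant $\e$ tends to zero. For fermions the result is global in time and holds for large data with bounded mass, second moments and entropy. Every sequence of weak solutions with convergent initial data has a subsequence that converges strongly in $L^1$ to a renormalized solution with defect measure, and the limit satisfies the H-theorem. Vacuum and saturated regions are allowed. The proof rests on a decomposition of the Pauli blocking factor and on a regularity estimate in momentum obtained from the Radon transform. For both fermions and bosons, we also show that the quantum solution exists, for small $\e$, on any compact time interval on which the Landau equation has a classical solution. The error is then $O(\e^2)$ in a weighted uniform norm, and this rate is optimal.
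\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The quantum Boltzmann equation in the weak-coupling regime}

This paper concerns the quantum Boltzmann equation of Uehling and Uhlenbeck \cite{UU33},
\begin{equation}\label{eq:UU}
\pa_tf+p\cdot\nabla_xf=Q_\e(f),\quad (t,x,p)\in(0,\infty)\times\R^3\times\R^3,
\end{equation}
where
\[
Q_\e(f):=\int_{\R^3}\int_{\Sp}B_\e\,\Xi\dd\omega\dd p_*,\quad
\Xi:=f'f_*'(1+\theta\hbar f)(1+\theta\hbar f_*)-ff_*(1+\theta\hbar f')(1+\theta\hbar f_*').
\]
The number $\e\in(0,1)$ is the scaled Planck constant, and
\[
\hbar:=\e^3
\]
is the volume of a quantum cell. We take $\theta=1$ for bosons and $\theta=-1$ for fermions. In the latter case $0\le f\le1/\hbar$. The symbols $f_*,f',f_*'$ stand for the values of $f$ at $p_*$ and at
\[
p'=p-((p-p_*)\cdot\omega)\omega,\quad p_*'=p_*+((p-p_*)\cdot\omega)\omega.
\]
In the weak-coupling regime the kernel is given by the symmetrized Born approximation \cite{BCEP05,ESY04}:
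\[
B_\e=\frac{|(p-p_*)\cdot\omega|}{4\e^4}\left[\Phi\left(\frac{|p'-p|}\e\right)+\theta\,\Phi\left(\frac{|p_*'-p|}\e\right)\right]^2 .
\]
Here $\Phi(|\xi|)$ is, up to a constant factor, the Fourier transform of a radial pair potential. We always assume that $\Phi$ is real, continuous and not identically zero, and that
\begin{equation}\label{eq:Phi}
\lim_{r\to\infty}\Phi(r)=0,\quad \int_0^\infty\left(r|\Phi(r)|+r^3\Phi(r)^2\right)\dd r<\infty .
\end{equation}

As $\e\to0$, the collision frequency grows like $\e^{-2}$ and the momentum transfer shrinks like $\e$. The expected limit is the Landau equation
\begin{equation}\label{eq:L}
\pa_tf+p\cdot\nabla_xf=Q_L(f):=\nabla_p\cdot(\bar a\nabla_pf-\bar bf)=\bar a:\nabla_p^2f+8\pi\Lambda f^2,
\end{equation}
with $\bar a=a*_pf$, $\bar b=b*_pf$ and
\[
a(z):=\frac\Lambda{|z|}\left(I-\frac{z\otimes z}{|z|^2}\right),\quad b(z):=-\frac{2\Lambda z}{|z|^3},\quad \Lambda:=\frac\pi2\int_0^\infty r^3\Phi(r)^2\dd r .
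\]
The Coulomb kernel thus appears for every such potential.

Earlier work on this limit concerns the collision operator or the spatially homogeneous equation. Benedetto and Pulvirenti \cite{BP07} proved that $Q_\e(f)\to Q_L(f)$ for a fixed smooth $f$. See \cite{GPTW25} for a related limit of operators in which the quantum statistics survive. In the homogeneous case, He, Lu and Pulvirenti \cite{HLP21} proved weak convergence of solutions for fermions and for isotropic bosons. He, Lu, Pulvirenti and Zhou \cite{HLPZ24} then obtained an error $O(\e^\vartheta)$, $\vartheta\le1$, for local-in-time homogeneous solutions in weighted Sobolev spaces.

For inhomogeneous fermionic equations with large data, the known classical limits keep the collision mechanism fixed and remove only the Pauli factors. This was done by Dolbeault \cite{Dol94} for a fixed integrable Boltzmann kernel, by Sampaio \cite{Sam26} for the Landau--Fermi--Dirac equation, and by Hyun \cite{Hyu26} for a Fokker--Planck model. Choi, Hwang and Song \cite{CHS26} treated the Fermi--Dirac BGK model, the relaxation approximation of \eqref{eq:UU}. They assumed only moment and entropy bounds, and allowed vacuum and saturation. Their theorem is our starting point: we prove its counterpart for \eqref{eq:UU} itself, under the same assumptions on the data.

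For classical particles, compactness of solutions of \eqref{eq:L} goes back to Lions \cite{Lio94a}. Villani \cite{Vil96} constructed global renormalized solutions with defect measure, and Alexandre and Villani \cite{AV02,AV04} obtained such solutions as grazing limits of the classical Boltzmann equation. We follow their general plan of renormalization, velocity averaging and lower semicontinuity. Their cancellations use the bilinearity of the collision operator, which is lost in \eqref{eq:UU}. We know of no earlier result on the limit from \eqref{eq:UU} to \eqref{eq:L} for large inhomogeneous data.

\subsection{Main results}

Write $\mathsf T:=\pa_t+p\cdot\nabla_x$ and $N_f:=\int f\dd p$. We begin with fermions. A \emph{weak solution} of \eqref{eq:UU} with datum $f_0$ is a distributional solution $f\in C([0,\infty);L^1(\R^6))$ such that $f(0)=f_0$, $0\le f\le1/\hbar$, the total mass and momentum are constant, and
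\[
\iint|p|^2f(t)\dd x\dd p\le\iint|p|^2f_0\dd x\dd p,\quad \iint|x-tp|^2f(t)\dd x\dd p\le\iint|x|^2f_0\dd x\dd p .
\]
Such solutions exist whenever $0\le f_0\le1/\hbar$ has finite mass and second moments; see Proposition \ref{prop:exist}.

Following \cite{AV04,Vil96}, we call $f\ge0$ a \emph{renormalized solution with defect measure} of \eqref{eq:L} with datum $f_0$ if the following conditions hold.
\begin{enumerate}
\item[(i)] The map $t\mapsto f(t)$ is weakly continuous in $L^1(\R^6)$, $f(0)=f_0$, the mass is constant, and $\iint(1+|x|^2+|p|^2+|\log f|)f\dd x\dd p$ is locally bounded in time.
\item[(ii)] For almost every $(t,x)$ and every $L>0$, the truncation $f\wedge L:=\min\{f,L\}$ lies in $H^1_{\rm loc}(\R^3_p)$. We set $\nabla_pf:=\nabla_p(f\wedge L)$ on $\{f<L\}$.
\item[(iii)] For every concave $\beta\in C^2([0,\infty))$ with $\beta(0)=0$ and $0\le\beta'(z)\le C/(1+z)$, and every $0\le\varphi\in C_c^\infty([0,\infty)\times\R^6)$,
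\begin{equation}\label{eq:ren}
\begin{aligned}
-\iiint\beta(f)\,\mathsf T\varphi-\iint\beta(f_0)\varphi(0)
&\ge\iiint\beta(f)\left(\bar a:\nabla_p^2\varphi+2\bar b\cdot\nabla_p\varphi\right)\\
&\quad+\iiint\Big[8\pi\Lambda f\big(f\beta'(f)-\beta(f)\big)-\beta''(f)\,\bar a\nabla_pf\cdot\nabla_pf\Big]\varphi .
\end{aligned}
\end{equation}
\end{enumerate}
A prime on $\beta$ always denotes a derivative. The difference of the two sides of \eqref{eq:ren} is the defect measure. The Landau entropy dissipation is
\[
\mathscr D(f):=\frac12\iiint_{\{ff_*>0\}}\frac{a(p-p_*):\big(f_*\nabla_pf-f(\nabla_pf)_*\big)^{\otimes2}}{ff_*}\dd p_*\dd p\dd x .
\]

The obstacle to a large-data limit is that the Pauli factors are not small. The collisions produce a drift of formal size $\e^{-1}$. In the classical case it cancels because the jump rate is linear in the distribution of the collision partner. For fermions the rate contains the extra term $\hbar f_*f_*'$, and the entropy gives only $\iint\hbar f^2\lesssim|\log\e|^{-1}$, which cannot compensate for $\e^{-1}$. Nor can this term be absorbed directly by the dissipation, which vanishes when the partner lies inside a saturated region. We use the identity
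\begin{equation}\label{eq:key}
f_*'(1-\hbar f_*)=f_*'-\frac\hbar2\left(f_*^2+(f_*')^2\right)+\frac\hbar2(f_*-f_*')^2 .
\end{equation}
The first two terms on the right are linear in $f$ and in $\hbar f^2$, so the classical cancellation applies to them. The last term is symmetric under reversal of the collision. It is also bounded both by the unblocked jump rates and by the values of $\hbar f^2$. These properties make it negligible.

\begin{theorem}\label{thm:main}
Let $\theta=-1$, $\e_n\downarrow0$ and $\hbar_n=\e_n^3$. Suppose that $0\le f_{0,n}\le1/\hbar_n$, that $f_{0,n}\to f_0$ in $L^1(\R^6)$, and that
\[
\sup_n\iint(1+|x|^2+|p|^2+|\log f_{0,n}|)f_{0,n}\dd x\dd p<\infty .
\]
Let $f_n$ be any weak solution of \eqref{eq:UU} with $\e=\e_n$ and datum $f_{0,n}$. Then, along a subsequence,
\[
f_n\to f\ \text{ in }L^1((0,T)\times\R^6)\ \text{ for all }T>0,\qquad f_n(t)\rightharpoonup f(t)\ \text{ in }L^1(\R^6)\ \text{ for all }t\ge0,
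\]
where $f$ is a renormalized solution with defect measure of \eqref{eq:L} with datum $f_0$. It conserves momentum, and for every $t\ge0$,
\begin{align}
\iint|p|^2f(t)\dd x\dd p&\le\limsup_n\iint|p|^2f_{0,n}\dd x\dd p,\label{eq:energy}\\
\iint f(t)\log f(t)\dd x\dd p+\int_0^t\mathscr D(f(s))\dd s&\le\limsup_n\iint f_{0,n}\log f_{0,n}\dd x\dd p.\label{eq:H}
\end{align}
\end{theorem}

As in \cite{CHS26}, truncation at the Pauli bound provides admissible data.

\begin{corollary}\label{cor:canon}
Let $f_0\ge0$ and $(1+|x|^2+|p|^2+|\log f_0|)f_0\in L^1(\R^6)$. Then Theorem \ref{thm:main} applies to $f_{0,n}=f_0\wedge\hbar_n^{-1}$, and the right-hand sides of \eqref{eq:energy} and \eqref{eq:H} are the energy and the entropy of $f_0$.
\end{corollary}

\begin{remark}
We do not prove that the defect measure vanishes or that the limit is unique. The same limitations are present in the existence theory \cite{Vil96} for \eqref{eq:L} and in the limits \cite{AV04,Sam26}. Assumption \eqref{eq:Phi} requires no derivative of $\Phi$. It excludes the Yukawa potential, for which $\Lambda$ diverges logarithmically.
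\end{remark}

Our second result is quantitative and includes bosons. With $\langle p\rangle=(1+|p|^2)^{1/2}$, set
\[
\|h\|_\ell:=\|\langle p\rangle^\ell h\|_{L^\infty},\quad \|h\|_{\ell,j}:=\sum_{|\alpha|\le j}\|\pa_p^\alpha h\|_\ell .
\]
When the collision partner is frozen, the quadratic part of $Q_\e$ obeys a comparison principle. We use this to place all derivatives on the Landau solution, so that no derivative of the quantum solution has to be estimated. The leading error is described by
\[
\mathcal K(g)(p):=\frac1{24}\int_0^\infty r^5\Phi^2\dd r\int_{\Sp}\int_{\omega^\perp}\left[g(p+k)\,\pa_\omega^4g(p)-g(p)\,\pa_\omega^4g(p+k)\right]\dd k\dd\omega,\quad \pa_\omega:=\omega\cdot\nabla_p .
\]

\begin{theorem}\label{thm:rate}
Let $\theta=\pm1$, $\ell>3$, and $\int_0^\infty(1+r)^{\ell+5}|\Phi|\dd r<\infty$. Let $g\ge0$ solve \eqref{eq:L} on $[0,T]\times\R^6$. Assume that $\pa_p^\alpha g$ is continuous for $|\alpha|\le4$ and that $\sup_{t\le T}\|g(t)\|_{\ell,4}<\infty$. There are $\e_0,\delta_0,C>0$, depending only on this bound and on $T,\ell,\Phi$, with the following property. If $\e\le\e_0$, $f_0^\e\ge0$ and $\|f_0^\e-g(0)\|_\ell\le\delta_0$, then \eqref{eq:UU} has a unique solution $f^\e\ge0$ on $[0,T]$ with datum $f_0^\e$ and with $\|f^\e(t)\|_\ell$ bounded. It satisfies
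\begin{equation}\label{eq:rate}
\sup_{0\le t\le T}\|f^\e(t)-g(t)\|_\ell\le C\left(\|f_0^\e-g(0)\|_\ell+\e^2\right).
\end{equation}
If $\mathcal K(g)\not\equiv0$, then also
\begin{equation}\label{eq:sharp}
\liminf_{\e\to0}\ \e^{-2}\sup_{0\le t\le T}\|f^\e(t)-g(t)\|_\ell>0 .
\end{equation}
\end{theorem}

\begin{remark}
No smallness, lower bound, or decay in $x$ is imposed on $g$, so periodic and homogeneous solutions are included. Solutions $g$ as above exist locally for large smooth data whose derivatives have Gaussian decay in $p$ \cite{HST19}. They exist for all $T$ near a Maxwellian on the torus \cite{Guo02}, and for such large data in the homogeneous case \cite{GS25}. If $g(0)=\rho_0(x)|p|^4e^{-|p|^2}$, then $\mathcal K(g)>0$ at $t=0$, $p=0$, wherever $\rho_0>0$. Hence the exponent $2$ cannot be improved.
\end{remark}

Section \ref{sec:structure} describes the collision operator and the weak solutions for fixed $\e$. Section \ref{sec:compact} proves strong compactness. Section \ref{sec:limit} identifies the limit and proves Theorem \ref{thm:main} and Corollary \ref{cor:canon}. Section \ref{sec:rate} proves Theorem \ref{thm:rate}, using only Sections \ref{sec:coord} and \ref{sec:cancel}.

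\section{Structure of the collision operator}\label{sec:structure}

Constants may depend on $\Phi$. They are independent of $\e$ unless written $C_\e$.

\subsection{Collision coordinates}\label{sec:coord}

We use Carleman's variables $q=p'-p$ and $k=p_*'-p$. Then $q\perp k$, and
\[
p,\quad p'=p+q,\quad p_*'=p+k,\quad p_*=p+q+k
\]
are the vertices of a rectangle. By the coarea formula, the measure $\mathrm dm=\delta(q\cdot k)\dd q\dd k$ has the three expressions
\begin{align}
\mathrm dm&=r\dd r\dd\omega\dd k, &&q=r\omega,\quad k\in\omega^\perp,\label{eq:m1}\\
\mathrm dm&=|k|^{-1}r\dd r\dd\alpha\dd k, &&k\in\R^3,\quad q=r\,e_\alpha(k),\label{eq:m2}\\
\mathrm dm&=|y|^{-1}r\dd r\dd\alpha\dd y, &&y=q+k\in\R^3,\quad r<|y|,\quad q=\tfrac{r^2}{|y|^2}y+r\sqrt{1-\tfrac{r^2}{|y|^2}}\,e_\alpha(y).\label{eq:m3}
\end{align}
Here $r=|q|$, and $e_\alpha(z)$, $0\le\alpha<2\pi$, runs through the unit circle of $z^\perp$. The measure $|(p-p_*)\cdot\omega|\dd\omega\dd p_*$ corresponds to $2\dd m$. Note that $m$ is homogeneous of degree $4$.

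Both $m$ and $\Xi$ are symmetric in $(q,k)$. We use this to make $q$ the small transfer. Define
\[
\kappa(r,s):=\frac{\Phi(r)^2\,(\Phi(r)+\theta\Phi(s))^2}{\Phi(r)^2+\Phi(s)^2},
\]
with $\kappa(r,s)=0$ if $\Phi(r)=0$. Then $\kappa(r,s)+\kappa(s,r)=(\Phi(r)+\theta\Phi(s))^2$, and
\begin{equation}\label{eq:kappa}
0\le\kappa(r,s)\le2\Phi(r)^2,\quad |\kappa(r,s)-\Phi(r)^2|\le2|\Phi(r)\Phi(s)| .
\end{equation}
It follows that
\[
Q_\e(f)=\int\ke\,\Xi\dd m,\quad \ke:=\e^{-4}\kappa\left(\frac{|q|}\e,\frac{|k|}\e\right)=W_\e+Y_\e,\quad W_\e:=\e^{-4}\Phi\left(\frac{|q|}\e\right)^2 .
\]
By \eqref{eq:m1} and \eqref{eq:kappa}, $Y_\e\dd m$ is the dilation by $\e$ of a fixed signed measure of total variation at most $16\pi^2(\int r|\Phi|\dd r)^2$.

The measure $\mathrm dm\dd p$ and the kernel $\ke$ are invariant under $q\mapsto-q$ and under
\[
\tau_1:(p,q,k)\mapsto(p+q,-q,k),\quad \tau_2:(p,q,k)\mapsto(p+q+k,-q,-k).
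\]
The map $\tau_1$ exchanges primed and unprimed momenta, and $\tau_2$ exchanges starred and unstarred ones.

Set $U_j[h]:=|h|*|\cdot|^{-j}$ for $j=1,2$, and let $B_R$ be the ball of radius $R$ in $\R^3_p$. From \eqref{eq:m2}--\eqref{eq:kappa},
\begin{equation}\label{eq:basic}
\int\ke\,(\e^2+|q|^2)\left(|h_*|+|h_*'|\right)\dd m\le CU_1[h](p),\quad \int_{B_R}U_j[h]\dd p\le C_R\|h\|_{L^1}.
\end{equation}
Finally, let $\mathrm d\nu:=r^3\Phi(r)^2\dd r\dd\omega$, a finite measure on $(0,\infty)\times\Sp$. Comparing \eqref{eq:m1} with \eqref{eq:m2} gives
\begin{equation}\label{eq:radon}
\int\int_{\omega^\perp}\omega\otimes\omega\,F(k)\dd k\dd\nu=2\int_{\R^3}a(k)F(k)\dd k,\quad
\int_{\Sp}\int_{\omega^\perp}F(k)\dd k\dd\omega=2\pi\int_{\R^3}\frac{F(k)}{|k|}\dd k .
\end{equation}

\subsection{Linear cancellations}\label{sec:cancel}

Define
\[
\cS h:=\int\ke(h_*'-h_*)\dd m,\quad \cA[h,\varphi]:=\int\ke h_*'(\varphi'-\varphi)\dd m,\quad \cB[h,\varphi]:=\int\ke h_*(\varphi'-\varphi)\dd m .
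\]
The next lemma adapts the cancellation lemma of \cite{ADVW00} and the duality estimate of \cite{AV02} to our kernel.

\begin{lemma}\label{lem:cancel}
\textup{(i)} There is a finite signed measure $S$ with $S(\R^3)=8\pi\Lambda$ such that $\cS h(p)=\int h(p+\e y)\,S(\mathrm dy)$. In particular, $\cS$ is uniformly bounded on $L^1$ and $L^\infty$, and $\cS h\to8\pi\Lambda h$ in $L^1$ for every $h\in L^1$.

\textup{(ii)} If $h\in L^1(\R^3)$ and $\varphi\in C_c^2(B_R)$, $R\ge1$, then
\[
\|\cA[h,\varphi]\|_{L^1}+\|\cB[h,\varphi]\|_{L^1}\le C_R\|\varphi\|_{C^2}\|h\|_{L^1},
\]
and $\cB[h,\varphi]\to(a*h):\nabla^2\varphi+2(b*h)\cdot\nabla\varphi$ in $L^1(\R^3)$ as $\e\to0$.
\end{lemma}

\begin{proof}
(i) Use \eqref{eq:m2} for $h_*'$ and \eqref{eq:m3} for $h_*$. The contribution of $W_\e$ to $\cS h$ is then
\[
\int h(p+\e y)\,\frac{2\pi}{|y|}\int_{|y|}^\infty r\Phi(r)^2\dd r\dd y .
\]
This kernel is nonnegative, with integral $4\pi^2\int r^3\Phi^2\dd r=8\pi\Lambda$. The contribution of $Y_\e$ to $S$ is the difference of two images of the same finite measure, so its total mass is zero.

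(ii) The average of $q$ over $\alpha$ is $0$ in \eqref{eq:m2} and $r^2y/|y|^2$ in \eqref{eq:m3}. Taylor's formula therefore gives
\[
|\cA[h,\varphi]|+|\cB[h,\varphi]|\le C\|\varphi\|_{C^2}\left(U_1[h]+U_2[h]\right),
\]
which proves the bound on $B_{2R}$. For $|p|>2R$, only $p'\in B_R$ contributes, and then $|q|>1$. By $\tau_1$, the $L^1$ norm over this region is at most
\[
C_R\|\varphi\|_{L^\infty}\|h\|_{L^1}\int_{1/\e}^\infty r^3\Phi^2\dd r,
\]
which tends to zero.

For the limit on $B_{2R}$, use \eqref{eq:m3} with $|q|=\e r$. For fixed $p$, $r$ and $y\ne0$,
\[
\e^{-2}\int_0^{2\pi}(\varphi'-\varphi)\dd\alpha\to2\pi r^2\frac{y\cdot\nabla\varphi(p)}{|y|^2}+\frac{\pi r^2}2\left(I-\frac{y\otimes y}{|y|^2}\right):\nabla^2\varphi(p),
\]
and the left-hand side is bounded by $Cr^2(1+|y|^{-1})$. Moreover $\kappa(r,|k|/\e)\to\Phi(r)^2$ by \eqref{eq:kappa}. Multiply by $h(p+y)|y|^{-1}r\,\kappa(r,|k|/\e)$ and apply dominated convergence in $(r,y,p)$.
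\end{proof}

\subsection{Weak solutions for fixed Planck constant}

From here to the end of Section \ref{sec:limit}, $\theta=-1$. We need the following form of the velocity averaging theorem of DiPerna, Lions and Meyer \cite{DLM91}.

\begin{lemma}\label{lem:aver}
Let $(u_n)$ be bounded in $L^\infty((0,T)\times\R^6)$. Suppose that, for each compact set $K$,
\[
|\langle\mathsf Tu_n,\varphi\rangle|\le C_K\sum_{|\alpha|\le2}\|\pa_p^\alpha\varphi\|_{L^\infty}\quad\text{for all test functions supported in }K .
\]
Then $\int u_n\psi\dd p$ is relatively compact in $L^1_{\rm loc}((0,T)\times\R^3)$ for each $\psi\in C_c^\infty(\R^3)$.
\end{lemma}

Indeed, by the Hahn--Banach theorem, $\mathsf Tu_n$ is locally a sum of $p$-derivatives of bounded measures. Such measures are bounded in $W^{-1/2,r}_{\rm loc}$ for $r>1$ close to $1$. The $L^r$ theorem of \cite{DLM91} allows any number of $p$-derivatives, and less than one $(t,x)$-derivative, in the source.

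Write $\Xi=G^+-G^-$, where $G^+:=f'f_*'(1-\hbar f)(1-\hbar f_*)$, and set
\[
\eta_\hbar(z):=z\log z+\hbar^{-1}(1-\hbar z)\log(1-\hbar z),\quad
\mathscr D_\e(f):=\frac14\iiint\ke\,(G^+-G^-)\log\frac{G^+}{G^-}\dd m\dd p\dd x .
\]
The existence statement below is essentially due to Lions \cite{Lio94b}. We include a proof for our kernel, and we show that every weak solution satisfies the entropy inequality.

\begin{proposition}\label{prop:exist}
If $0\le f_0\le1/\hbar$ and $(1+|x|^2+|p|^2)f_0\in L^1$, then \eqref{eq:UU} has a weak solution. Every weak solution satisfies
\begin{equation}\label{eq:He}
\iint\eta_\hbar(f(t))\dd x\dd p+\int_0^t\mathscr D_\e(f(s))\dd s\le\iint\eta_\hbar(f_0)\dd x\dd p .
\end{equation}
\end{proposition}

\begin{proof}
The Pauli bound implies $U_1[f]\le C_\e N_f^{2/3}$ and $N_f^{5/3}\le C_\e\int|p|^2f\dd p$; for the latter see \cite[Lemma 2.1]{CHS26}. Hence \eqref{eq:basic} and $\tau_1$ give
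\begin{equation}\label{eq:L1}
\iiint\ke\,(f+f')(f_*+f_*')\dd m\dd p\dd x\le C_\e\iint|p|^2f\dd x\dd p .
\end{equation}
Thus $Q_\e(f)\in L^\infty_tL^1_{x,p}$ for a weak solution, and the chain rule holds along almost every characteristic.

\emph{Step 1: existence.} The kernel $B_\e\mathbf 1_{\{|p-p_*|\le j\}}$ is integrable in $(p_*,\omega)$. For such kernels Dolbeault \cite{Dol94} gives a global solution $0\le f^j\le1/\hbar$ that conserves the moments of $1,p,|p|^2$ and $|x-tp|^2$. By \eqref{eq:L1}, the functions $f^j(t,x+tp,p)$ are uniformly Lipschitz in $t$ with values in $L^1$. After extraction, $f^j(t)\rightharpoonup f(t)$ in $L^1$ for every $t$, and $f$ has the required moment properties. By Lemma \ref{lem:aver} we may also assume that $f^j(t,x,\cdot)\rightharpoonup f(t,x,\cdot)$ weakly-$*$ in $L^\infty(\R^3)$ for almost every $(t,x)$.

Fix such a point. We claim that $\Xi(f^j)\rightharpoonup\Xi(f)$ weakly-$*$ in $L^\infty(\mathrm dm\dd p)$. The quartic terms of $\Xi$ cancel. Up to $\tau_1$ and $\tau_2$, each remaining monomial has the form $h_1(p)h_2(p+q)h_3(p+k)$ with $h_i\in\{1,f^j\}$. Test it against $\psi_1(p)\psi_2(q)\psi_3(k)$ with $\psi_i\in C_c(\R^3)$. For fixed $p$, the function
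\[
\omega\mapsto\int_{\omega^\perp}\psi_3(k)h_3(p+k)\dd k
\]
is the great-circle transform of $e\mapsto\int_0^\infty s\psi_3(se)h_3(p+se)\dd s$, which converges weakly in $L^2(\Sp)$. This transform is compact: its eigenvalues on spherical harmonics are $2\pi P_l(0)$, where $P_l$ is the Legendre polynomial, and they tend to zero. Hence the integral in $(q,k)$ converges boundedly for every $p$. Integrating against $\psi_1h_1$ proves the claim.

By \eqref{eq:m2} and \eqref{eq:m3}, the contribution of $\{|q|+|k|>R\}$ to the collision term tends to zero in $L^1_{\rm loc}$ as $R\to\infty$, uniformly in $j$. So $f$ solves \eqref{eq:UU}, and \eqref{eq:L1} gives $f\in C([0,\infty);L^1)$.

\emph{Step 2: entropy.} Let $f$ be any weak solution. For $0<\delta<1$, put
\[
\eta^\delta(z):=\int_0^z\log\frac{s+\delta}{1-\hbar s+\delta}\dd s .
\]
Then $\eta^\delta\to\eta_\hbar$ and $|\eta^\delta(z)|\le C_\e z(1+|\log z|)$. The function $f|\log f|$ is integrable because $f$ is bounded and
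\begin{equation}\label{eq:neglog}
-z\log z\le Vz+e^{-V},\quad V:=|x|^2+|p|^2 .
\end{equation}
Let $G_\delta^\pm$ be obtained from $G^\pm$ by adding $\delta$ to each of its four factors. The chain rule and the symmetries give
\[
\iint\eta^\delta(f(t))+\frac14\int_0^t\iiint\ke\,(G^+-G^-)\log\frac{G_\delta^+}{G_\delta^-}=\iint\eta^\delta(f_0).
\]
We apply the inequality $\log_+\frac{s_1+\delta}{s_2+\delta}\le s_1/s_2$ to each pair of factors. Where $G^+>G^-$, the negative part of $(G^+-G^-)\log(G_\delta^+/G_\delta^-)$ is then at most
\[
G^+\log_+(G_\delta^-/G_\delta^+)\le ff_*'+f'f_*+2f'f_*' .
\]
A symmetric bound holds where $G^->G^+$. These bounds are integrable by \eqref{eq:L1}, so Fatou's lemma yields \eqref{eq:He}.
\end{proof}

\section{Uniform estimates and compactness}\label{sec:compact}

Let $f_n$ be as in Theorem \ref{thm:main}, and fix $T>0$. We often omit the index $n$. On $[0,1/\hbar]$ we have
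\begin{equation}\label{eq:eta}
0\le\eta_\hbar(z)-(z\log z-z)\le\hbar z^2\le z .
\end{equation}
Together with \eqref{eq:He} and \eqref{eq:neglog}, this gives
\begin{equation}\label{eq:unif}
\sup_n\sup_{t\le T}\iint(1+|x|^2+|p|^2+|\log f_n|)f_n\dd x\dd p<\infty .
\end{equation}
Splitting at the level $\hbar_n^{-1/2}$, we deduce that
\begin{equation}\label{eq:small}
\sup_{t\le T}\iint\hbar_nf_n^2\dd x\dd p\le\frac{C}{|\log\hbar_n|}\to0 .
\end{equation}

\subsection{The renormalized equation}

The partner enters the collision through the two rates
\[
\gamma^+:=f_*'(1-\hbar f_*),\quad \gamma^-:=f_*(1-\hbar f_*') .
\]
They are nonnegative, they are exchanged by $\tau_1$, and $\gamma^+-\gamma^-=f_*'-f_*$. Expanding both sides shows that
\begin{equation}\label{eq:Xi}
\Xi=(1-\hbar f)\left[\gamma^+(f'-f)+f(f_*'-f_*)\right]+\hbar\gamma^-f(f'-f).
\end{equation}

Let $\mathfrak B$ be the set of concave $\beta\in C^2([0,\infty))$ such that $\beta(0)=0$ and $\beta'$ has compact support. For $\beta\in\mathfrak B$ and $n$ large, define
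\[
\widetilde\beta_n(z):=\int_0^z\frac{\beta'(s)}{1-\hbar_ns}\dd s,\quad
\Gamma(z_1,z_2):=\beta(z_1)+\beta'(z_1)(z_2-z_1)-\beta(z_2)\ge0 .
\]
Then $|\widetilde\beta_n(z)-\beta(z)|\le C\hbar_n(z\wedge1)$. With $u:=\beta(f)$, the chain rule and \eqref{eq:Xi} give
\begin{equation}\label{eq:renorm}
\mathsf T\widetilde\beta_n(f)=\mathcal G_n+\mathcal P_n+\mathcal J_n+f\beta'(f)\,\cS f-\mathcal R_n,
\end{equation}
where
\begin{align*}
\mathcal G_n&:=\int\ke\gamma^+\Gamma(f,f')\dd m\ge0, &\mathcal P_n&:=\hbar f\widetilde\beta_n'(f)\int\ke\gamma^-f'\dd m\ge0,\\
\mathcal J_n&:=\int\ke\gamma^+(u'-u)\dd m, &\mathcal R_n&:=\hbar f^2\widetilde\beta_n'(f)\int\ke\gamma^-\dd m .
\end{align*}
For fixed $n$, every term on the right of \eqref{eq:renorm} is bounded by $C_\e U_1[f]$. Since $\hbar=\e^3$, \eqref{eq:basic} also gives
\begin{equation}\label{eq:R}
0\le\mathcal R_n\le C\e\,U_1[f].
\end{equation}

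The delicate term is $\mathcal J_n$. We estimate it in terms of
\[
\cE_R[u]:=\int_{B_R}\int\ke\gamma^+(u'-u)^2\dd m\dd p .
\]

\begin{lemma}\label{lem:pauli}
Let $f\in L^1(\R^3)$ with $0\le f\le1/\hbar$, let $u\in L^\infty(\R^3)$, and let $\varphi\in C_c^2(B_R)$, $R\ge1$. Put $d:=\hbar f^2\le f$. Then
\begin{equation}\label{eq:J}
\iint\ke\gamma^+(u'-u)\varphi\dd m\dd p=\int u\left(\cB[f,\varphi]-\varphi\,\cS f\right)\dd p+\mathrm{Err},
\end{equation}
where
\begin{equation}\label{eq:err1}
|\mathrm{Err}|\le C\|\varphi\|_{C^2}\left(N_d+N_d^{1/2}\,\cE_{2R}[u]^{1/2}\right).
\end{equation}
If $\varphi=\psi^2$ with $\psi\in C_c^2(B_R)$, then also
\begin{equation}\label{eq:err2}
|\mathrm{Err}|\le C_\psi N_f+C_\psi N_f^{1/2}\left(\iint\ke\gamma^+(u'-u)^2\psi^2\dd m\dd p\right)^{1/2}.
\end{equation}
The constants depend on $R$ and $\|u\|_{L^\infty}$, but not on $\e$ or $f$.
\end{lemma}

\begin{proof}
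Identity \eqref{eq:key} reads $\gamma^+=f_*'-\frac12(d_*+d_*')+e$, where $e:=\frac\hbar2(f_*-f_*')^2$. The function $e$ is invariant under $\tau_1$. Since $\hbar|f_*-f_*'|\le1$ and $|f_*-f_*'|=|\gamma^+-\gamma^-|$,
\begin{equation}\label{eq:e}
0\le e\le\tfrac12(\gamma^++\gamma^-),\quad e\le\tfrac12(d_*+d_*').
\end{equation}
Apply $\tau_1$ to the terms containing $u'$. This gives \eqref{eq:J} with
\[
\mathrm{Err}=-\frac12\int u\left(\cA[d,\varphi]+\cB[d,\varphi]\right)\dd p-\frac12J,\quad J:=\iint\ke\,e\,(u'-u)(\varphi'-\varphi)\dd m\dd p .
\]
By Lemma \ref{lem:cancel}, the first term is at most $C\|\varphi\|_{C^2}N_d$ in absolute value.

The region $\Omega:=\{p,p'\in B_{2R}\}$ is invariant under $\tau_1$. The two bounds in \eqref{eq:e}, together with \eqref{eq:basic}, give
\[
\iint_\Omega\ke\,e\,(u'-u)^2\le\cE_{2R}[u],\quad \iint_\Omega\ke\,e\,|q|^2\le CN_d .
\]
The Cauchy--Schwarz inequality then bounds the part of $J$ on $\Omega$. Outside $\Omega$, the integrand vanishes unless $|q|\ge1$ and one of $p,p'$ lies in $B_R$. By $\tau_1$ and \eqref{eq:basic}, that part is at most $C\|\varphi\|_{L^\infty}N_d$. This proves \eqref{eq:err1}.

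For \eqref{eq:err2}, the first bound in \eqref{eq:e} and $\tau_1$ give
\[
|J|\le\iint\ke\gamma^+|u'-u|\left(2|\psi|\,|\psi'-\psi|+|\psi'-\psi|^2\right)\dd m\dd p .
\]
By $\tau_1$ and \eqref{eq:basic}, $\iint\ke\gamma^+|\psi'-\psi|^2\le C_\psi N_f$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

We shall use the particular functions
\[
\beta_L(z):=\int_0^z(1-s/L)_+^2\dd s\in\mathfrak B,\quad L\ge1 .
\]
They satisfy $0\le z-\beta_L(z)\le z\wedge(z^2/L)$. Hence \eqref{eq:unif} implies
\begin{equation}\label{eq:remove}
\lim_{L\to\infty}\sup_n\sup_{t\le T}\|f_n(t)-\beta_L(f_n(t))\|_{L^1}=0 .
\end{equation}

\begin{proposition}\label{prop:diss}
For all $R,L\ge1$,
\begin{equation}\label{eq:diss}
\sup_n\int_0^T\int\cE_R[f_n\wedge L]\dd x\dd t<\infty .
\end{equation}
For each $\beta\in\mathfrak B$, the same bound holds with $\beta(f_n)$ in place of $f_n\wedge L$, and $\mathcal G_n+\mathcal P_n$ is bounded in $L^1((0,T)\times\R^3\times B_R)$.
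\end{proposition}

\begin{proof}
Choose $\psi\in C_c^\infty(\R^3_p)$ equal to $1$ on $B_R$. Multiply \eqref{eq:renorm} by $\psi^2$ and integrate over $(0,T)\times\R^6$. Lemma \ref{lem:cancel}, \eqref{eq:R}, \eqref{eq:err2} and the mass bound give
\begin{equation}\label{eq:GP}
\iiint\psi^2(\mathcal G_n+\mathcal P_n)\le C+CX_n^{1/2},\quad X_n:=\iiint\psi^2\int\ke\gamma^+(u'-u)^2\dd m<\infty .
\end{equation}

First take $\beta=\beta_{2L}$. Then $-\beta''\ge(\beta')^2/L$, so $\exp(\beta/L)$ is concave. Put $\Delta:=\beta(z_2)-\beta(z_1)\in[-L,L]$. The tangent line inequality for $\exp(\beta/L)$ gives
\[
\Gamma(z_1,z_2)\ge L\left(e^{\Delta/L}-1\right)-\Delta\ge c_L\Delta^2 .
\]
The left-hand side of \eqref{eq:GP} is thus at least $c_LX_n$, so $X_n$ is bounded. Since $\beta_{2L}'\ge\frac14$ on $[0,L]$, we obtain \eqref{eq:diss}.

Any $\beta\in\mathfrak B$ is a Lipschitz function of $z\wedge L$ for $L$ large. The other assertions therefore follow from \eqref{eq:diss} and \eqref{eq:GP}.
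\end{proof}

\subsection{Regularity in momentum}

The rate of jumps from $p$ in the direction $\omega$ is essentially the integral of $f$ over the plane $p+\omega^\perp$. We bound it from below by a more regular quantity. For $f=f(p)$, set
\[
f^\flat:=e^{-|p|^2}(f\wedge1),\quad H_\omega(p):=\int_{\omega^\perp}f^\flat(p+k)\dd k .
\]
The function $H_\omega$ depends on $p$ only through $s=p\cdot\omega$. Its Fourier transform in $s$ is the restriction of $\widehat{f^\flat}$ to the line $\R\omega$. Plancherel's theorem in polar coordinates gives the second of the bounds
\begin{equation}\label{eq:H1}
0\le H_\omega\le\pi,\quad \int_{\Sp}\int_\R|\pa_sH_\omega|^2\dd s\dd\omega=c\|f^\flat\|_{L^2}^2\le C .
\end{equation}
We write
\[
D_\e v(p,r,\omega):=\frac{v(p+\e r\omega)-v(p)}{\e r}.
\]

\begin{lemma}\label{lem:reg}
Let $f\in L^1(\R^3)$ with $0\le f\le1/\hbar$, and let $R,L\ge1$. Put $v:=f\wedge L$ and $\mathcal M:=1+N_f+\cE_R[v]$. Then
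\begin{equation}\label{eq:HD}
\int_{B_R}\int H_\omega|D_\e v|^2\dd\nu\dd p\le C\mathcal M .
\end{equation}
For $0\le\chi\in C_c^\infty(B_R)$ and $|y|\le1$,
\begin{equation}\label{eq:transl}
\|(\chi v)(\cdot+y)-\chi v\|_{L^2}^6\le C(|y|+\e^2)\mathcal M .
\end{equation}
The constants depend on $R,L,\chi$, but not on $\e$ or $f$.
\end{lemma}

\begin{proof}
We have $\gamma^+\ge f^\flat(p+k)(1-\hbar f_*)\ge f^\flat(p+k)-\hbar f_*$, and therefore
\[
W_\e f^\flat(p+k)\le\ke\gamma^++\hbar\ke f_*+|Y_\e| .
\]
Multiply by $(v'-v)^2\le L^2$ and integrate in $\mathrm dm\dd p$ over $p\in B_R$. By \eqref{eq:m1} with $q=\e r\omega$, the left-hand side becomes that of \eqref{eq:HD}. The right-hand side is at most $\cE_R[v]+C\e N_f+C$. This proves \eqref{eq:HD}.

Next put $w_\omega:=\chi H_\omega v$, so that
\[
D_\e w_\omega=\chi H_\omega D_\e v+v(\cdot+\e r\omega)\,D_\e(\chi H_\omega).
\]
By \eqref{eq:H1} and \eqref{eq:HD}, $\int\|D_\e w_\omega\|_{L^2}^2\dd\nu\le C\mathcal M$. We also have
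\[
\int_0^\infty r\Phi(r)^2(1-\cos rs)\dd r\ge c\,(s^2\wedge1).
\]
Indeed, the integral is continuous, positive for $s\ne0$, comparable to $s^2$ near $0$, and has a positive limit at infinity. Plancherel's theorem now gives
\[
\int_{\Sp}\int\mu(\xi\cdot\omega)|\widehat{w_\omega}(\xi)|^2\dd\xi\dd\omega\le C\mathcal M,\quad \mu(s):=(1+s^2)\wedge\e^{-2}.
\]

We average over $\omega$, as in the proof of the $L^2$ averaging lemma \cite{GLPS88}. By \eqref{eq:radon}, the function $w:=\int w_\omega\dd\omega$ equals $2\pi U_1[f^\flat]\chi v$. Since $\int_{\Sp}\mu(\xi\cdot\omega)^{-1}\dd\omega\le C(|\xi|^{-1}+\e^2)$, the Cauchy--Schwarz inequality yields
\[
\int\frac{|\widehat w(\xi)|^2}{|\xi|^{-1}+\e^2}\dd\xi\le C\mathcal M,\quad\text{and hence}\quad \|w(\cdot+y)-w\|_{L^2}^2\le C(|y|+\e^2)\mathcal M .
\]
The function $U_1[f^\flat]$ is Lipschitz with a universal constant. On $B_{R+1}$ it is at least $c\int_{B_R}f^\flat\ge c'\|\chi v\|_{L^1}$. So $X:=\|(\chi v)(\cdot+y)-\chi v\|_{L^2}^2$ satisfies
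\[
\|\chi v\|_{L^1}^2\,X\le C(|y|+\e^2)\mathcal M .
\]
Since $v\le L$, we also have $X\le C\|\chi v\|_{L^1}$, and \eqref{eq:transl} follows.
\end{proof}

Estimate \eqref{eq:transl} requires no lower bound on the density, so vacuum needs no separate treatment.

\subsection{Strong compactness}

\begin{proposition}\label{prop:compact}
Along a subsequence, $f_n\to f$ in $L^1((0,T)\times\R^6)$ for every $T$, and $f_n(t)\rightharpoonup f(t)$ in $L^1$ for every $t$. The limit satisfies condition \textup{(i)}, conserves momentum, and obeys \eqref{eq:energy}.
\end{proposition}

\begin{proof}
Fix $\beta=\beta_L$ and let $u_n:=\beta(f_n)$. By Lemmas \ref{lem:cancel} and \ref{lem:pauli},
\begin{equation}\label{eq:Jbound}
\left|\int\mathcal J_n\varphi\dd p\right|\le C\|\varphi\|_{C^2}\left(N_{f_n}+N_{f_n}^{1/2}\cE_{2R}[u_n]^{1/2}\right),\quad\varphi\in C_c^2(B_R).
\end{equation}
By Proposition \ref{prop:diss}, the right-hand side is bounded in $L^1_{t,x}$, and the other source terms in \eqref{eq:renorm} are bounded in $L^1_{\rm loc}$. Lemma \ref{lem:aver} thus applies to $\widetilde\beta_n(f_n)=u_n+O(\hbar_n)$.

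Let $\zeta_\delta$ be a mollifier in $p$. The functions $u_n*_p\zeta_\delta$ are uniformly bounded, and uniformly Lipschitz in $p$. By Lemma \ref{lem:aver}, they are relatively compact in $L^1_{\rm loc}$ for each $\delta$. On the other hand, \eqref{eq:transl} and \eqref{eq:diss} give
\[
\lim_{\delta\to0}\limsup_n\|u_n-u_n*_p\zeta_\delta\|_{L^1(K)}=0\quad\text{for every compact }K .
\]
So $(u_n)$ is relatively compact in $L^1_{\rm loc}$. By \eqref{eq:remove} and the tightness in \eqref{eq:unif}, $(f_n)$ is relatively compact in $L^1((0,T)\times\R^6)$.

We turn to equicontinuity in time. Let $0\le\varphi\in C_c^\infty(\R^6)$ and $0\le s<t\le T$. Test \eqref{eq:renorm} with $\varphi$, discard $\mathcal G_n+\mathcal P_n$, and use \eqref{eq:Jbound}. This gives
\[
\iint\left(\widetilde\beta_n(f_n(t))-\widetilde\beta_n(f_n(s))\right)\varphi\dd x\dd p\ge-C_{L,\varphi}(t-s)^{1/2}.
\]
By \eqref{eq:remove}, it follows that $\liminf_n\iint(f_n(t_n)-f_n(s_n))\varphi\ge0$ whenever $0\le t_n-s_n\to0$. By tightness, the same holds with $\|\varphi\|_{L^\infty}-\varphi$ in place of $\varphi$. Since the mass is constant, $\iint(f_n(t_n)-f_n(s_n))\varphi\to0$.

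The Arzel\`a--Ascoli and Dunford--Pettis theorems now give a weakly continuous limit with $f_n(t)\rightharpoonup f(t)$ for all $t$. The remaining assertions follow from \eqref{eq:unif} and weak lower semicontinuity, with a diagonal extraction as $T\to\infty$.
\end{proof}

\section{Passage to the limit and entropy inequality}\label{sec:limit}

From now on $f$ denotes the limit. We parametrize collisions by $q=\e_nr\omega$ and $k\in\omega^\perp$, so that
\begin{equation}\label{eq:rescale}
\kappa_{\e_n}|q|^2\dd m=\sigma_n\dd k\dd\nu,\quad \sigma_n:=\frac{\kappa(r,|k|/\e_n)}{\Phi(r)^2}\to1\quad\text{a.e.}
\end{equation}
Let $H_n$ and $H$ be the plane integrals $H_\omega$ associated with $f_n$ and $f$. Translations are continuous in $L^1$. After one more extraction we therefore have, almost everywhere for $\mathrm dk\dd\nu\dd p\dd x\dd t$,
\begin{equation}\label{eq:ae}
f_n,\ f_n'\to f(p),\quad (f_n)_*,\ (f_n)_*'\to f(p+k),\quad H_n\to H .
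\end{equation}
In particular $\gamma_n^\pm\to f(p+k)$.

\subsection{Convergence of the difference quotients}

\begin{lemma}\label{lem:grad}
The limit $f$ satisfies condition \textup{(ii)}. For $L\ge1$, put $v_n:=f_n\wedge L$ and $v:=f\wedge L$. Then, for every compact $K\subset[0,\infty)\times\R^6$,
\[
H_nD_{\e_n}v_n\rightharpoonup H\,\pa_\omega v\quad\text{weakly in }L^2(K;L^2(\nu)).
\]
\end{lemma}

\begin{proof}
The sequence is bounded by \eqref{eq:HD} and \eqref{eq:diss}. Let $Z$ be a weak limit point on all compact sets, and write
\[
H_nD_{\e_n}v_n=D_{\e_n}(H_nv_n)-v_n'\,D_{\e_n}H_n .
\]
The functions $H_n,v_n,v_n'$ converge boundedly almost everywhere. By \eqref{eq:H1}, $D_{\e_n}H_n$ is locally bounded in $L^2$, so it converges weakly to $\pa_\omega H$. Testing against smooth functions of $(t,x,p)$ multiplied by bounded functions of $(r,\omega)$, we find
\begin{equation}\label{eq:Z}
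Z=\pa_\omega(Hv)-v\,\pa_\omega H .
\end{equation}

Multiply by $\omega$ and integrate against $\nu$. Let $A:=a*_pf^\flat$. By \eqref{eq:radon}, for almost every $(t,x)$,
\[
\nabla_p\cdot(Av)-v\,\nabla_p\cdot A=\frac12\int\omega Z\dd\nu\in L^2_{\rm loc}(\R^3_p).
\]
If $f(t,x,\cdot)\not\equiv0$, then $A$ is of class $C^1$ in $p$ and positive definite at every $p$. Test the last identity with $A^{-1}\psi$, where $\psi\in C_c^1(B_R;\R^3)$. This gives $|\int v\,\nabla_p\cdot\psi\dd p|\le C(t,x,R)\|\psi\|_{L^2}$, so $v(t,x,\cdot)\in H^1_{\rm loc}$. The same is trivially true if $f(t,x,\cdot)\equiv0$. The product rule in \eqref{eq:Z} now gives $Z=H\pa_\omega v$.
\end{proof}

We shall combine this with an elementary fact, valid on any measure space. If $Z_n\rightharpoonup Z$ in $L^2$, $w_n\ge0$, and $\liminf_nw_n\ge w\ge0$ almost everywhere, then
\begin{equation}\label{eq:lsc}
\liminf_n\int w_nZ_n^2\ge\int wZ^2 .
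\end{equation}
Indeed, $(w_n\wedge w\wedge M)^{1/2}Z_n\rightharpoonup(w\wedge M)^{1/2}Z$ for each $M$, and we may let $M\to\infty$.

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In view of Proposition \ref{prop:compact} and Lemma \ref{lem:grad}, it remains to prove \eqref{eq:ren} and \eqref{eq:H}.

\emph{Step 1: the terms that converge.} Let $\beta\in\mathfrak B$, and test \eqref{eq:renorm} with $0\le\varphi\in C_c^\infty([0,\infty)\times\R^6)$. The left-hand side converges to that of \eqref{eq:ren}. We discard $\mathcal P_n\ge0$, and $\mathcal R_n$ disappears by \eqref{eq:R}.

By Lemma \ref{lem:cancel} and the strong convergence of $f_n$,
\[
\mathcal S_{\e_n}f_n\to8\pi\Lambda f,\quad \mathcal B_{\e_n}[f_n,\varphi]\to\bar a:\nabla_p^2\varphi+2\bar b\cdot\nabla_p\varphi\quad\text{in }L^1((0,T)\times\R^6).
\]
The functions $\beta(f_n)$ and $f_n\beta'(f_n)$ converge boundedly almost everywhere. The error in \eqref{eq:J} tends to zero in $L^1_{t,x}$ by \eqref{eq:err1}, \eqref{eq:small} and Proposition \ref{prop:diss}. Consequently,
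\[
\iiint\left(\mathcal J_n+f_n\beta'(f_n)\mathcal S_{\e_n}f_n\right)\varphi\to
\iiint\Big[\beta(f)\left(\bar a:\nabla_p^2\varphi+2\bar b\cdot\nabla_p\varphi\right)+8\pi\Lambda f\big(f\beta'(f)-\beta(f)\big)\varphi\Big].
\]

\emph{Step 2: the quadratic term.} Choose $L\ge1$ with $\operatorname{supp}\beta'\subset[0,L)$. Taylor's formula gives
\[
\Gamma(z_1,z_2)\ge\Theta(z_1,z_2)(z_2\wedge L-z_1\wedge L)^2,\quad \Theta(z_1,z_2):=-\int_0^1(1-s)\beta''(z_1+s(z_2-z_1))\dd s .
\]
The function $\Theta$ is continuous and nonnegative, and $\Theta(z,z)=-\beta''(z)/2$. By \eqref{eq:rescale},
\[
\varphi\,\mathcal G_n\ge\int w_n\,|H_nD_{\e_n}v_n|^2\dd\nu,\quad w_n:=\frac{\varphi\,\Theta(f_n,f_n')}{H_n^2}\int_{\omega^\perp}\sigma_n\gamma_n^+\dd k,
\]
where $w_n:=0$ if $H_n=0$. On $\{H>0\}$, \eqref{eq:ae} and Fatou's lemma give
\[
\liminf_nw_n\ge-\frac{\varphi\,\beta''(f)}{2H^2}\int_{\omega^\perp}f(p+k)\dd k .
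\]
On $\{H=0\}$, the plane integral of $f$ vanishes. Hence Lemma \ref{lem:grad}, \eqref{eq:lsc} and \eqref{eq:radon} yield
\[
\liminf_n\iiint\varphi\,\mathcal G_n\ge-\frac12\iiint\varphi\,\beta''(f)\int\int_{\omega^\perp}f(p+k)|\pa_\omega f(p)|^2\dd k\dd\nu=-\iiint\varphi\,\beta''(f)\,\bar a\nabla_pf\cdot\nabla_pf .
\]
This proves \eqref{eq:ren} for $\beta\in\mathfrak B$.

\emph{Step 3: general renormalizations.} Let $\beta$ be as in (iii). Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The function $\beta^j(z):=\int_0^z\beta'(s)\chi(s/j)\dd s$ belongs to $\mathfrak B$ and agrees with $\beta$ on $[0,j]$. Moreover,
\[
0\le z(\beta^j)'(z)\le\beta^j(z)\le C\log(1+z).
\]
By the inequalities of H\"older and Jensen,
\[
\int_{B_R}(|\bar a|+|\bar b|)\log(1+f)\dd p\le C_RN_f\|\log(1+f)\|_{L^4(B_R)}\le C_RN_f\log(2+N_f).
\]
The last function lies in $L^\infty(0,T;L^1_x)$, because $N_f\log N_f\le\int f(\log f+|p|^2+C)\dd p$. We may therefore let $j\to\infty$ in \eqref{eq:ren}, using Fatou's lemma for the term with $\beta''$ and dominated convergence for the others.

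\emph{Step 4: the entropy inequality.} Fix $t,R,L$ and $\zeta\in C_c([0,L))$ with $0\le\zeta\le1$. We work on the set where $0<s<t$ and $|x|,|p|,|k|\le R$, with the measure $\mathrm dk\dd\nu\dd p\dd x\dd s$. Let $\zeta_n$ be the product of the values of $\zeta(f_n)$ at $p,p',p_*,p_*'$. Where $\zeta_n\ne0$, identity \eqref{eq:Xi} reads
\[
\frac{\Xi_n}{\e_nr}=\left[(1-\hbar_nf_n)\gamma_n^++\hbar_nf_n\gamma_n^-\right]D_{\e_n}v_n(p)-f_n(1-\hbar_nf_n)\,D_{\e_n}v_n(p+k).
\]
After multiplication by $\zeta_n$, both coefficients converge boundedly almost everywhere. Also $H_n(p+k)=H_n(p)$. With $\widetilde f:=f(\cdot+k)$, Lemma \ref{lem:grad} therefore gives
\[
Z_n:=\zeta_nH_n\frac{\Xi_n}{\e_nr}\rightharpoonup\zeta(f)^2\zeta(\widetilde f)^2\,H\left(\widetilde f\,\pa_\omega f-f\,\pa_\omega\widetilde f\right)\quad\text{weakly in }L^2 .
\]
Since $(G^+-G^-)\log(G^+/G^-)\ge2\,\Xi^2/(G^++G^-)$,
\[
\int_0^t\mathscr D_{\e_n}(f_n)\dd s\ge\int w_nZ_n^2,\quad w_n:=\frac{\sigma_n}{2(G_n^++G_n^-)H_n^2},
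\]
where $w_n:=0$ if the denominator vanishes. Almost everywhere on $\{f\widetilde f>0\}$ we have $H>0$ and $w_n\to(4f\widetilde fH^2)^{-1}$. Apply \eqref{eq:lsc}, and then let $\zeta\uparrow1$ and $R,L\to\infty$. By \eqref{eq:radon},
\[
\liminf_n\int_0^t\mathscr D_{\e_n}(f_n)\dd s\ge\frac14\int_{\{f\widetilde f>0\}}\frac{|\widetilde f\,\pa_\omega f-f\,\pa_\omega\widetilde f|^2}{f\widetilde f}\dd k\dd\nu\dd p\dd x\dd s=\int_0^t\mathscr D(f)\dd s .
\]
Finally, \eqref{eq:He}, \eqref{eq:eta}, \eqref{eq:small} and conservation of mass give
\[
\iint f_n(t)\log f_n(t)+\int_0^t\mathscr D_{\e_n}(f_n)\dd s\le\iint f_{0,n}\log f_{0,n}+o(1).
\]
The entropy is weakly lower semicontinuous under the bounds \eqref{eq:unif}, and \eqref{eq:H} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:canon}]
Since $\hbar_n<1$, we have $f_{0,n}\le f_0$ and $f_{0,n}|\log f_{0,n}|\le f_0|\log f_0|$. Both assertions follow by dominated convergence.
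\end{proof}

\section{Rate of convergence}\label{sec:rate}

We return to $\theta=\pm1$, with $\ell$ and $\Phi$ as in Theorem \ref{thm:rate}. Set $w(p):=\langle p\rangle^{-\ell}$. The quartic terms of $\Xi$ cancel, so
\[
Q_\e(f)=\cQ(f,f)+\theta\hbar\,\cC(f),
\]
where
\[
\cQ(f,h):=\int\ke\left(f_*'h'-f_*h\right)\dd m,\quad
\cC(f):=\int\ke\left[f_*f_*'(f'-f)+ff'(f_*'-f_*)\right]\dd m .
\]

\begin{lemma}\label{lem:sup}
For functions of $p$, the following estimates hold uniformly in $\e$:
\begin{align}
\|\cQ(f,h)\|_\ell&\le C\e^{-2}\|f\|_\ell\|h\|_\ell,\label{eq:s1}\\
\hbar\,\|\cC(f)-\cC(g)\|_\ell&\le C\e\left(\|f\|_\ell+\|g\|_\ell\right)^2\|f-g\|_\ell,\label{eq:s2}\\
\|\cQ(f,h)\|_\ell&\le C\|f\|_\ell\|h\|_{\ell,2}.\label{eq:s3}
\end{align}
If $g\in C^4$ and $\|g\|_{\ell,4}\le M$, then
\begin{equation}\label{eq:s4}
\|Q_\e(g)-Q_L(g)\|_\ell\le C_M\e^2,\quad \e^{-2}\left(Q_\e(g)-Q_L(g)\right)\to\mathcal K(g)\quad\text{pointwise}.
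\end{equation}
\end{lemma}

\begin{proof}
For $|s|\le1$ and $j=0,2,4$,
\begin{equation}\label{eq:tools}
w(p+sq)\le C\langle q\rangle^\ell w(p),\quad \int_{q^\perp}w(p+sq+k)\dd k\le C,\quad \int_{\R^3}W_\e|q|^j\langle q\rangle^\ell\frac{\mathrm dq}{|q|}\le C\e^{j-2}.
\end{equation}
Each monomial in $\cQ$ and $\cC$ contains an unstarred factor and a starred factor. We use the first bound in \eqref{eq:tools} for the former and the second bound for the latter. Since $\ke\le2W_\e$, this proves \eqref{eq:s1} and \eqref{eq:s2}.

Let $\delta_q^2h(p):=\frac12(h(p+q)+h(p-q))-h(p)$. The symmetry $q\mapsto-q$ gives
\[
\cQ(f,h)=\int\ke f(p+k)\,\delta_q^2h(p)\dd m+h\,\cS f .
\]
Now \eqref{eq:s3} follows from \eqref{eq:tools} with $j=2$ and Lemma \ref{lem:cancel}(i).

The bracket in $\cC(g)$ vanishes at $q=0$, and its linear part in $q$ is odd. Taylor's formula and \eqref{eq:tools} thus give $\hbar\|\cC(g)\|_\ell\le C_M\e^3$. Next,
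\[
\cQ(g,g)=\int(W_\e+Y_\e)\left[g(p+k)\,\delta_q^2g(p)-g(p)\,\delta_q^2g(p+k)\right]\dd m .
\]
By \eqref{eq:kappa}, the contribution of $Y_\e$ is at most
\[
C_Mw(p)\int|Y_\e||q|^2\langle q\rangle^\ell\dd m\le C_M\e^2w(p).
\]
If $(q,k)$ is replaced by $\e(q,k)$, the bracket is $o(\e^2)$. By dominated convergence, this contribution is therefore $o(\e^2)$ at each $p$.

In the contribution of $W_\e$, expand
\[
\delta_q^2g=\tfrac12(q\cdot\nabla)^2g+\tfrac1{12}\int_{-1}^1(1-|s|)^3(q\cdot\nabla)^4g(\cdot+sq)\dd s .
\]
By \eqref{eq:radon}, the second-order terms give
\[
(a*g):\nabla^2g-g\sum_{i,j}a_{ij}*\pa_i\pa_jg .
\]
This equals $Q_L(g)$, because $a=\Lambda\nabla^2|z|$ and $\Delta^2|z|=-8\pi\delta_0$. The fourth-order terms are bounded by $C_M\e^2w$, by \eqref{eq:tools} with $j=4$. After division by $\e^2$, they converge to $\mathcal K(g)$ by dominated convergence.
\end{proof}

The proof of Theorem \ref{thm:rate} uses a comparison principle for the linear operator $\cQ(f,\cdot)$. For the classical Boltzmann equation, such principles were exploited in \cite{GPV09,Sil16}.

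\begin{proof}[Proof of Theorem \ref{thm:rate}]
Put $M:=2+\sup_{t\le T}\|g(t)\|_{\ell,4}$, and take $\e$ so small that $\hbar M\le1$.

\emph{Step 1: local solutions.} If $0\le f\le Mw$, the Pauli or Bose factors lie in $[0,2]$. By \eqref{eq:tools}, $Q_\e(f)+\lambda f\ge0$ for $\lambda=CM\e^{-2}$ with $C$ large. Let $0\le f_0\le(M-1)w$. By \eqref{eq:s1} and \eqref{eq:s2}, the map
\[
f\mapsto e^{-\lambda t}f_0(x-tp,p)+\int_0^te^{-\lambda(t-s)}\left(Q_\e(f)+\lambda f\right)(s,x-(t-s)p,p)\dd s
\]
is a contraction of the set $\{0\le f\le Mw\}$ on a time interval whose length depends only on $\e$ and $M$. The same estimates give uniqueness among solutions with $\|f(t)\|_\ell$ bounded.

\emph{Step 2: comparison.} Suppose that $f=f^\e$ exists on $[0,T_1]\subset[0,T]$, with $0\le f\le Mw$. The difference $h:=f-g$ solves
\begin{equation}\label{eq:diff}
\mathsf Th=\cQ(f,h)+F,\quad F:=\cQ(h,g)+\theta\hbar\left(\cC(f)-\cC(g)\right)+Q_\e(g)-Q_L(g).
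\end{equation}
Let $\mu(t):=\sup_{s\le t}\|h(s)\|_\ell$. Lemma \ref{lem:sup} provides $C_1$, independent of $\e$ and $T_1$, such that
\[
|F|\le C_1(\mu+\e^2)w,\quad \cQ(f,w)\le C_1w .
\]
The operator $\cQ(f,\cdot)+\lambda$ is bounded for $\|\cdot\|_\ell$ and preserves positivity. By its Duhamel series, the solution of the linear equation in \eqref{eq:diff} is monotone in the initial value and in the source $F$. Let $y(t)$ solve
\[
\dot y=C_1y+C_1(\mu+\e^2),\quad y(0)=\|h(0)\|_\ell .
\]
Then $\mathsf T(yw)-\cQ(f,yw)\ge|F|$, so $|h|\le yw$. Since $y$ is nondecreasing, $\mu\le y$. Hence $\dot y\le2C_1(y+\e^2)$, and
\[
\mu(t)\le e^{2C_1T}\left(\|h(0)\|_\ell+\e^2\right),\quad 0\le t\le T_1 .
\]
Choose $\e_0$ and $\delta_0$ so that the right-hand side is at most $1$. Then $f(T_1)\le(M-1)w$, and Step 1 extends the solution by a fixed time. After finitely many steps we reach $T$, which proves \eqref{eq:rate}.

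\emph{Step 3: optimality.} Suppose that $\mu(T)=o(\e^2)$ along a sequence $\e\to0$. Test \eqref{eq:diff} with $\varphi\in C_c^\infty((0,T)\times\R^6)$. By $\tau_1$,
\[
\int\cQ(f,h)\varphi\dd p=\int h\,\cB[f,\varphi]\dd p .
\]
Since $\ell>3$, the density $N_f$ is uniformly bounded, so this term is $O(\mu(T))$ by Lemma \ref{lem:cancel}. The transport term and the first two terms of $F$ are also $O(\mu(T))$. Divide by $\e^2$ and use \eqref{eq:s4}. We obtain $\iiint\mathcal K(g)\varphi=0$ for every $\varphi$. Since $\mathcal K(g)$ is continuous, it vanishes identically. This proves \eqref{eq:sharp}.
\end{proof}

\end{document}
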